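# Berezin–Li–Yau inequalities for the Stokes operator: a remainder of optimal order and Riesz exponents below one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ilyin proved a Li–Yau bound for the sum of the first $m$ Dirichlet Stokes eigenvalues on an open set of finite measure in $\mathbb R^n$. We strengthen it in two ways, with no further assumption on the set. First, we add an explicit positive term of order $m^{1+1/n}$ that depends only on the volume. This order is optimal. Second, we show that the equivalent Berezin inequality keeps its sharp semiclassical constant for Riesz means of some order $\gamma_0<1$, independent of the set and of the dimension. Both results also hold for the Dirichlet Laplacian.

## 1. Introduction

Let $n\ge2$, and let $\Omega\subset\mathbb R^n$ be open with $0<|\Omega|<\infty$. Write $|\Omega|=\omega_nR^n$, where $\omega_n$ is the volume of the unit ball. Let $V$ be the $H^1$-closure of the divergence-free fields in $C_0^\infty(\Omega;\mathbb C^n)$. The Stokes eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$ are those of the form $\|\nabla u\|^2$ on $V$. Put

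$$
\Lambda_m=\Big(\frac{(2\pi)^n\,m}{(n-1)\omega_n|\Omega|}\Big)^{2/n},\qquad
W_\gamma(\Lambda)=\frac{(n-1)|\Omega|}{(2\pi)^n}\int_{\mathbb R^n}(\Lambda-|\xi|^2)_+^\gamma\,d\xi ,
$$

where $s_\pm=\max(\pm s,0)$. The main theorem of Ilyin [I1] is the following analogue of the inequalities of Li–Yau [LY] and Berezin [B]:

$$
\sum_{k=1}^m\lambda_k\ge\frac n{n+2}\,m\Lambda_m\ \text{ for all }m,
\quad\text{equivalently}\quad
\sum_k(\Lambda-\lambda_k)_+\le W_1(\Lambda)\ \text{ for all }\Lambda. \tag{1}
$$

The constants are sharp, since $\lambda_m\sim\Lambda_m$ by Weyl's law.

### 1.1 Previous results

**The Stokes operator.** Let $I=\min_z\int_\Omega|x-z|^2dx$. Following Melas [M], Ilyin [I2] added to the first bound in (1) the term
$$\frac{n-1}{48}\frac{|\Omega|}{I}\,m\,\big(1-O(m^{-2/n})\big).$$
He also solved exactly the underlying minimisation problem for $\sum_k|\hat u_k|^2$, which shows that this method cannot give more than order $m$.

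Yıldırım Yolcu and Yolcu [YY] state a larger correction. As quoted and generalised in [CS], it is

$$
\frac1{n+2}\Big(\frac{(n-1)|\Omega|}{nI}\Big)^{1/2}m\sqrt{\Lambda_m}-O(m). \tag{2}
$$

The derivation in [CS] uses only the constraints of Ilyin's minimisation problem, and so conflicts with his exact solution. It relies on $\int_\delta^{\delta+1}t(t-s)^2dt\ge\frac12s^2-\frac23s+\frac14$, which fails for large $s\in[\delta,\delta+1]$. We nevertheless compare our result with (2) as stated.

Ji and Yolcu [JY] recently refined the bounds of [I2] and [YY]. I have not had access to their full text and make no numerical comparison with it. Note that any correction governed by $|\Omega|/I$ can be arbitrarily small at fixed volume.

**The Dirichlet Laplacian.** For general sets, the known volume-only improvements at Riesz order one are an exponentially small relative gain [FLP] and, for bounded sets, a term of order $m$ [WX]. Remainders of surface order, or nearly so, are known for Riesz orders $\gamma\ge3/2$ [W], for planar domains under boundary hypotheses [KVW], and for convex domains [FL].

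Frank and Larson [FL] proved that on *convex* domains Berezin's inequality holds for some dimension-dependent order $\gamma<1$. Order $\gamma=0$ is Pólya's conjecture, which is open in general. Tang and Wang [TW] recently proved it for bounded simply connected planar domains. By Kelliher's comparison [K], their result carries over to the Stokes operator on sufficiently regular domains of that class. Summing Pólya's inequality improves (1) only by a term of order $m^{2/n}$.

### 1.2 New results

Set $\beta_n=\dfrac n8\sqrt{\pi\big(1+\tfrac n2\big)}$.

**Theorem 1.** *Let $u_1,\dots,u_m\in H_0^1(\Omega;\mathbb C^n)$ be divergence-free and orthonormal in $L^2$. Then, for all $\Lambda>0$,*

$$
\sum_{k=1}^m\big(\Lambda-\|\nabla u_k\|^2\big)\le\frac{W_1(\Lambda)}{1+\beta_n/(R\sqrt\Lambda)}, \tag{3}
$$

*and*

$$
\sum_{k=1}^m\|\nabla u_k\|^2\ \ge\ \frac n{n+2}\,m\Lambda_m+\frac2{n+2}\,\frac{\beta_n\,m\Lambda_m}{\beta_n+R\sqrt{\Lambda_m}}. \tag{4}
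$$

*If $n=2$, then also*

$$
\sum_{k=1}^m\|\nabla u_k\|^2\ge\frac{2\pi m^2}{|\Omega|}(1+\delta_m),\qquad
\delta_m=\int_0^1\frac{2r(1-r^2)}{1+r\sqrt{\pi m}}\,dr\ge\frac1{2+2\sqrt m}. \tag{5}
$$

*In particular, these bounds hold with $\lambda_k$ in place of $\|\nabla u_k\|^2$.*

Since $R\sqrt{\Lambda_m}=2\pi\omega_n^{-2/n}(m/(n-1))^{1/n}$, the new term in (4) is at least $c_n|\Omega|^{-2/n}m^{1+1/n}$ for all $m\ge1$, with $c_n>0$. In the plane, (5) gives

$$
\sum_{k=1}^m\lambda_k\ge\frac{2\pi}{|\Omega|}\Big(m^2+\frac14m^{3/2}\Big),
$$

and the actual coefficient $\sqrt m\,\delta_m$ of $m^{3/2}$ increases to $4/(3\sqrt\pi)=0.752\ldots$

To compare with (2), use $I\ge\frac n{n+2}R^2|\Omega|$ and measure corrections in units of $m\sqrt{\Lambda_m}/((n+2)R)$. The leading coefficient in (2) is at most $\sqrt{(n-1)(n+2)}/n<1.07$. In (4) it is $2\beta_n>1.25$, which grows like $n^{3/2}$. In (5) it exceeds $3$.

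**Theorem 2.** *There are absolute constants $\gamma_0<1$ and $c_0>0$ such that, for every $n\ge2$, every open $\Omega\subset\mathbb R^n$ of finite measure, every $\gamma\in[\gamma_0,1]$ and every $\Lambda>0$,*

$$
\sum_k(\Lambda-\lambda_k)_+^\gamma\le W_\gamma(\Lambda)\Big(1-c_0\min\Big\{1,\frac{n^{3/2}}{R\sqrt\Lambda}\Big\}\Big). \tag{6}
$$

A bound by $W_\gamma$ at one order implies the corresponding bound at all higher orders, by integration in $\Lambda$. So (6) strengthens (1) even without its remainder.

**Proposition 3.** *The order of the remainder in (4) is optimal. For a cube,*
$$\sum_{k=1}^m\lambda_k\le\frac n{n+2}m\Lambda_m+C_n|\Omega|^{-2/n}m^{1+1/n}.$$

**Theorem 4.** *Inequalities (3), (4) and (6) hold for scalar functions and the Dirichlet Laplacian, with the factor $n-1$ in $\Lambda_m$ and $W_\gamma$ replaced by $1$.*

The constants in the remainders are not claimed to be sharp. The value of $\gamma_0$ given by the proof is effective but very close to $1$, and Pólya's conjecture is not proved here.

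**Method.** The proof of (1) uses only the diagonal of the Fourier kernel of the spectral projection. We use the whole kernel and complete a square at each pair of frequencies. This bounds the deficit in (1) from below by the heat loss of $\Omega$, which is smallest for a ball.

Hilbert–Schmidt quantities of a related kind were used in [LS] to bound such deficits from above, and in [WX] to obtain the term of order $m$. The idea of spending a surface term to lower the Riesz exponent comes from [FL], though the implementation here is different.

## 2. Preliminaries

### 2.1 The Fourier picture

We extend functions by zero and use the unitary Fourier transform. Choose a measurable real orthonormal frame $e_1(\xi),\dots,e_n(\xi)$ with $e_n(\xi)=\xi/|\xi|$. We identify a field $u\in L^2(\mathbb R^n;\mathbb C^n)$ with the function $(\xi,i)\mapsto\hat u(\xi)\cdot e_i(\xi)$ in $L^2(X)$, where $X=\mathbb R^n\times\{1,\dots,n\}$. Divergence-free fields vanish outside $X'=\mathbb R^n\times\{1,\dots,n-1\}$.

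Multiplication by $1_\Omega$ becomes an orthogonal projection $\Pi$ on $L^2(X)$ with Hermitian kernel

$$
\Pi(x,y)=(2\pi)^{-n/2}\,\widehat{1_\Omega}(\xi-\eta)\;e_i(\xi)\cdot e_j(\eta),\qquad x=(\xi,i),\ y=(\eta,j).
$$

By Plancherel's theorem,

$$
\int_X|\Pi(x,y)|^2dy=(2\pi)^{-n}|\Omega|. \tag{7}
$$

Hence functions in the range of $\Pi$ are bounded, and $f(x)\Pi(x,y)\in L^2(X\times X)$ whenever $f\in L^2(X)$. If $\theta$ is the angle between $\xi$ and $\eta$, then

$$
\sum_{i<n}(e_i(\xi)\cdot e_n(\eta))^2=\sin^2\theta,\qquad
\sum_{i,j<n}(e_i(\xi)\cdot e_j(\eta))^2=n-1-\sin^2\theta. \tag{8}
$$

We always write $\eta=\xi+q$ and $d\nu(q)=|\widehat{1_\Omega}(q)|^2dq$. The measure $\nu$ is even and has total mass $|\Omega|$.

### 2.2 Completing the square

**Lemma 5.** *Let $Y$ be $X$ or $X'$. Let $K\in L^2(Y\times Y)$ be a Hermitian kernel, and let $w>0$ a.e. on $Y$. If $u_1,\dots,u_m$ are orthonormal in $L^2(Y)$ and $\int w|u_k|^2<\infty$, then*

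$$
\sum_{k=1}^m\Big(\langle u_k,Ku_k\rangle-\int w|u_k|^2\Big)\le\iint\frac{|K(x,y)|^2}{2\,(w(x)+w(y))}\,dx\,dy .
$$

*Proof.* Let $P(x,y)=\sum_ku_k(x)\overline{u_k(y)}$. Then $|P|$ is symmetric, and orthonormality gives $\int|P(x,y)|^2dy=\sum_k|u_k(x)|^2$. So the left side equals

$$
\iint\Big(\operatorname{Re}K\overline P-\frac{w(x)+w(y)}2\,|P|^2\Big)dx\,dy .
$$

Now apply $|K||P|-c|P|^2\le|K|^2/(4c)$ pointwise. ∎

### 2.3 Heat content

Let $Z$ be a standard Gaussian vector in $\mathbb R^n$. Define

$$
H(\tau)=\int e^{-\tau|q|^2}d\nu(q)=\mathbb E\,\big|\Omega\cap(\Omega+\sqrt{2\tau}\,Z)\big|,\qquad Q(\tau)=|\Omega|-H(\tau).
$$

We use the classical crossing principle of [KN]. Let $f,g$ be probability densities on $(0,\infty)$ with the same finite mean. Suppose $f\ge g$ on a bounded interval and $f\le g$ outside it. Then

$$
\int\varphi f\le\int\varphi g\quad\text{for every bounded continuous convex }\varphi\text{ on }[0,\infty). \tag{9}
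$$

Indeed, let $\ell$ be the affine function that agrees with $\varphi$ at the ends of the interval. Then $(\varphi-\ell)(f-g)\le0$ and $\int\ell\,(f-g)=0$.

**Lemma 6.** *For all $\tau>0$,*

$$
H(\tau)\le|\Omega|\Big(1+\frac n{2R}\sqrt{\frac\tau\pi}\Big)^{-2},\qquad
Q(\tau)\ge|\Omega|\Big(1+\frac Rn\sqrt{\frac\pi\tau}\Big)^{-1}.
$$

*Proof.* By the Riesz rearrangement inequality [LL, Theorem 3.7], $H(\tau)=\langle1_\Omega,e^{\tau\Delta}1_\Omega\rangle$ does not decrease when $\Omega$ is replaced by a ball $B$ of radius $R$.

For a unit vector $e$, the function $s\mapsto|B\cap(B+se)|$ is log-concave, since it comes from a convolution of log-concave functions. Its right derivative at $0$ is $-\omega_{n-1}R^{n-1}$. It is therefore at most $|\Omega|\exp(-\omega_{n-1}s/(\omega_nR))$ for $s\ge0$. Thus

$$
H(\tau)\le|\Omega|\,\mathbb Ee^{-S},\qquad S=\frac{\omega_{n-1}}{\omega_nR}\sqrt{2\tau}\,|Z| .
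$$

From $\mathbb E|Z|=\sqrt2\,\Gamma(\frac{n+1}2)/\Gamma(\frac n2)$ we get $\bar s:=\mathbb ES=\frac nR\sqrt{\tau/\pi}$.

Let $f$ be the density of $S$, and let $g(s)=4\bar s^{-2}se^{-2s/\bar s}$, which also has mean $\bar s$. The ratio $f/g=c\,s^{n-2}e^{-c's^2+2s/\bar s}$ is log-concave and tends to $0$ at infinity. So (9) applies and gives
$$\mathbb Ee^{-S}\le\int_0^\infty e^{-s}g(s)\,ds=(1+\bar s/2)^{-2}.$$
This is the first bound. The second follows from $(1+\bar s/2)^2\ge1+\bar s$. ∎

The next lemma uses in an essential way that $1_\Omega$ is an indicator function.

**Lemma 7.** *Let $h(q)=\min(1,|q|)$. Then $\int h^2d\nu\ge Q(1)$ and $\int h^{3/2}d\nu\le18\,Q(1)$.*

*Proof.* The first bound follows from $h^2\ge1-e^{-|q|^2}$.

For the second, note that $Q(\tau)=\frac12\mathbb E\|1_\Omega-1_\Omega(\cdot+\sqrt{2\tau}Z)\|_{L^1}$. The triangle inequality in $L^1$ gives $Q(4\tau)\le2Q(\tau)$.

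Given $q\neq0$, the least integer $j\ge0$ with $2^j|q|\ge1$ satisfies $h(q)\le2^{1-j}$. Since $2^{3/2}/(1-e^{-1})<5$, it follows that

$$
h(q)^{3/2}\le5\sum_{j\ge0}2^{-3j/2}\big(1-e^{-4^j|q|^2}\big).
$$

Integrating, we obtain
$$\int h^{3/2}d\nu\le5\sum_{j\ge0}2^{-3j/2}Q(4^j)\le5\,Q(1)\sum_{j\ge0}2^{-j/2}\le18\,Q(1).\qquad∎$$

## 3. Proof of Theorem 1

Let $a(\xi)=\Lambda-|\xi|^2$. Apply Lemma 5 on $X'$ with

$$
w=|a|,\qquad K(x,y)=\big(a(\xi)_++a(\eta)_+\big)\Pi(x,y).
$$

The kernel $K$ is square integrable by (7). Each $u_k$ vanishes outside $X'$ and satisfies $\Pi u_k=u_k$, so $\langle u_k,Ku_k\rangle=2\int a_+|u_k|^2$. Since $2a_+-|a|=a$, Lemma 5 and (8) give

$$
\sum_{k=1}^m\big(\Lambda-\|\nabla u_k\|^2\big)\le\frac1{(2\pi)^n}\iint\phi\big(a(\xi),a(\xi+q)\big)\,(n-1-\sin^2\theta)\,d\xi\,d\nu(q), \tag{10}
$$

where

$$
\phi(s,s')=\frac{(s_++s'_+)^2}{2(|s|+|s'|)}=\int_0^1\big((1-t)s+ts'\big)_+\,dt .
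$$

The last identity is checked separately for each choice of signs of $s$ and $s'$.

**Proof of (3).** Drop the term $-\sin^2\theta$ in (10), and put $p=1+n/2$. We have

$$
(1-t)a(\xi)+t\,a(\xi+q)=\Lambda-t(1-t)|q|^2-|\xi+tq|^2 .
$$

Integrate first in $\xi$, and then use $(1-s)_+^p\le e^{-ps}$. The right side of (10) is at most

$$
\frac{W_1(\Lambda)}{|\Omega|}\int_0^1\!\!\int\Big(1-\frac{t(1-t)|q|^2}\Lambda\Big)_+^p d\nu(q)\,dt
\le\frac{W_1(\Lambda)}{|\Omega|}\int_0^1H\Big(\frac{p\,t(1-t)}\Lambda\Big)dt .
$$

By Lemma 6, this is at most

$$
W_1(\Lambda)\int_0^1\big(1+\kappa\sqrt{t(1-t)}\big)^{-2}dt,\qquad\kappa=\frac n{2R}\sqrt{\frac p{\pi\Lambda}} .
$$

If $t$ is uniform on $(0,1)$, then $\sqrt{t(1-t)}$ has mean $\pi/8$ and the increasing density $4s/\sqrt{1-4s^2}$ on $(0,\frac12)$. So (9) applies with $g$ the uniform density on $(0,\pi/4)$. The last integral is therefore at most

$$
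\frac4\pi\int_0^{\pi/4}\frac{ds}{(1+\kappa s)^2}=\frac1{1+\pi\kappa/4}.
$$

Since $\pi\kappa/4=\beta_n/(R\sqrt\Lambda)$, this proves (3).

**Proof of (4).** Take $\Lambda=\Lambda_m$ in (3), and use $W_1(\Lambda_m)=\frac2{n+2}m\Lambda_m$.

**Proof of (5).** Let $n=2$. This time we keep the term $\sin^2\theta$, which comes from incompressibility. Use $\phi(s,s')\le\frac12(s_++s'_+)$ and the symmetry between $\xi$ and $\eta$ in (10). This gives

$$
\sum_{k=1}^m\big(\Lambda-\|\nabla u_k\|^2\big)\le W_1(\Lambda)-\frac1{(2\pi)^2}\iint a(\xi)_+\sin^2\theta\,d\xi\,d\nu(q). \tag{11}
$$

Identify $\mathbb R^2$ with $\mathbb C$ and put $z=q/\xi$. Then $\cos2\theta=\operatorname{Re}\frac{1+z}{1+\bar z}$. Expanding $(1+\bar z)^{-1}$ in a geometric series shows that the mean of $\cos 2\theta$ over a circle $|\xi|=\rho$ is $1-|z|^2$ if $|z|<1$, and $0$ if $|z|>1$. So the mean of $\sin^2\theta$ is

$$
\tfrac12\min(1,|q|^2/\rho^2)\ge\tfrac12\big(1-e^{-|q|^2/\rho^2}\big).
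$$

Its $\nu$-integral is at least $\frac12Q(\rho^{-2})$.

Take $\Lambda=\Lambda_m=4m/R^2$ and $\rho=r\sqrt{\Lambda_m}$. Lemma 6 gives $Q(\rho^{-2})\ge|\Omega|/(1+r\sqrt{\pi m})$. Under the normalised measure $a_+d\xi/\int a_+$, the variable $r$ has density $4r(1-r^2)$ on $(0,1)$. Hence the right side of (11) is at most $W_1(\Lambda_m)(1-\delta_m)$. Since $W_1(\Lambda_m)=\frac12m\Lambda_m=2\pi m^2/|\Omega|$, the first inequality in (5) follows.

Finally, the density $4r(1-r^2)$ has mean $8/15$. Jensen's inequality gives
$$\delta_m\ge\tfrac12\big(1+\tfrac8{15}\sqrt{\pi m}\big)^{-1}\ge(2+2\sqrt m)^{-1}.\qquad∎$$

## 4. Proof of Theorem 2

In this section $c$ and $C$ denote positive absolute constants. In particular, they do not depend on $n$. Write $\gamma=1-\varepsilon$ with $0\le\varepsilon\le\frac14$. Inequality (6) is invariant under dilations, so we may assume $\Lambda=n$.

### Step 1. A bounded comparison operator

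Put $\alpha(\xi)=\max(n-|\xi|^2,-1)$ and $D=\{|\xi|^2<n+1\}$. Define $a$ on $X$ by

$$
a(\xi,i)=\alpha(\xi)\quad(i<n),\qquad a(\xi,n)=-1 .
$$

Let $T=\Pi a\Pi$, acting on the range of $\Pi$. The function $b=a+1$ is bounded and supported in a set of finite measure. So $T+1=\Pi b\Pi$ is compact, by (7).

For $u\in V$ we have $\langle u,Tu\rangle\ge n\|u\|^2-\|\nabla u\|^2$. Let $\sigma_k$ be the finitely many positive eigenvalues of $T$. The min–max principle gives

$$
\sum_k(n-\lambda_k)_+^\gamma\le\sum_k\sigma_k^\gamma. \tag{12}
$$

### Step 2. A trace inequality

For nonzero $s,t\ge-1$ define

$$
F=s_+^\gamma+t_+^\gamma,\qquad G=(1-2\varepsilon)(s_-^\gamma+t_-^\gamma),\qquad
r=-\frac\gamma2(s-t)\big(|s|^{-\varepsilon}-|t|^{-\varepsilon}\big).
$$

We claim that, with $s=a(x)$ and $t=a(y)$,

$$
\sum_k\sigma_k^\gamma\le\iint_{X\times X}\frac{(F+r)^2}{2(F+G)}\,|\Pi(x,y)|^2\,dx\,dy. \tag{13}
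$$

Let $g=|a|^{-\varepsilon}-1$. It vanishes where $a=-1$, and it belongs to $L^2(X)$ because $2\varepsilon<1$. Consider the Hermitian kernel

$$
K=(F+r)\Pi=\Big[a(x)_+^\gamma+a(y)_+^\gamma-\frac\gamma2\big(b(x)-b(y)\big)\big(g(x)-g(y)\big)\Big]\Pi(x,y).
$$

After expansion, each term in the bracket is an $L^2$ function of one variable times a bounded function of the other. So each term of $K$ lies in $L^2(X\times X)$, by (7).

Let $u$ be a normalised eigenfunction of $T$ with eigenvalue $\sigma>0$. Then
$$\Pi u=u,\qquad \Pi(bu)=(\sigma+1)u,\qquad \int(\sigma-a)|u|^2=0.$$
Using the first two identities and then the third, we find

$$
\langle u,Ku\rangle=\int\big[2a_+^\gamma+\gamma g\,(\sigma-a)\big]|u|^2=\int\big[2a_+^\gamma+\gamma|a|^{-\varepsilon}(\sigma-a)\big]|u|^2 .
$$

Concavity of $\sigma\mapsto\sigma^\gamma$ gives $\gamma|a|^{-\varepsilon}\sigma\ge\sigma^\gamma-\varepsilon|a|^\gamma$. Therefore

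$$
\langle u,Ku\rangle\ge\sigma^\gamma+\int w|u|^2,\qquad w=a_+^\gamma+(1-2\varepsilon)a_-^\gamma .
$$

Here $w$ is bounded and positive a.e., and $w(x)+w(y)=F+G$. Lemma 5 now gives (13).

### Step 3. A pointwise estimate

Expanding the square gives

$$
\frac{(F+r)^2}{2(F+G)}\le\frac F2-\frac{FG}{2(F+G)}+|r|\Big(1+\frac{|r|}{2(F+G)}\Big). \tag{14}
$$

Since $1-2\varepsilon\ge\frac12$ and $s_-,t_-\le1$,

$$
\frac{FG}{2(F+G)}\ge\frac14\min(F,G)\ge\frac18\big[\min(s_+,t_-)+\min(t_+,s_-)\big]. \tag{15}
$$

For the last term of (14), put
$$\mu=\min(|s|,|t|),\qquad M=\max(|s|,|t|),\qquad \rho=M/\mu,\qquad d=|s-t|.$$
Then $M-\mu\le d\le2M$, $\;2(F+G)\ge M^\gamma$, and $|r|\le\frac d2M^{-\varepsilon}(\rho^\varepsilon-1)$. It follows that $1+|r|/(2(F+G))\le\rho^\varepsilon$. Moreover,

$$
\rho^\varepsilon-1\le2\varepsilon(\sqrt\rho-1)\le2\varepsilon\sqrt{d/\mu}.
$$

So the last term of (14) is at most $\varepsilon d^{3/2}\mu^{-1/2-\varepsilon}$.

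Let $\chi(s)=\max(1,|s|^{-3/4})$. Then $\mu^{-1/2-\varepsilon}\le\max(\chi(s),\chi(t))$. Also $\chi\ge\chi(-1)$ everywhere, and $d=0$ when $s=t=-1$. Hence

$$
|r|\Big(1+\frac{|r|}{2(F+G)}\Big)\le\varepsilon\,|s-t|^{3/2}\big[\chi(s)1_{s>-1}+\chi(t)1_{t>-1}\big]. \tag{16}
$$

We now insert (14)–(16) into (13). By (7), the term $F/2$ contributes exactly $W_\gamma(n)$. For the other terms we use the symmetry in $x$ and $y$, the sums (8), and the inequality $a(\eta,n)_-\ge\alpha(\eta)_-$. Together with (12), this gives

$$
\sum_k(n-\lambda_k)_+^\gamma\le W_\gamma(n)-\frac{n-1}{(2\pi)^n}\int\Big(\frac14J_0(q)-2\varepsilon J_1(q)\Big)d\nu(q), \tag{17}
$$

where

$$
\begin{aligned}
J_0(q)&=\int_{\mathbb R^n}\min\big(\alpha(\xi)_+,\alpha(\xi+q)_-\big)\,d\xi,\\
J_1(q)&=\int_D\chi(\alpha(\xi))\Big[|\alpha(\xi)-\alpha(\xi+q)|^{3/2}+(1+\alpha(\xi))^{3/2}\sin^2\theta\Big]d\xi .
\end{aligned}
$$

### Step 4. Estimates for $J_0$ and $J_1$

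Let $v=\omega_nn^{n/2}$ and $h=\min(1,|q|)$. We show that

$$
J_0(q)\ge c\,v\,h^2,\qquad J_1(q)\le C\,v\,h^{3/2}. \tag{18}
$$

In polar coordinates,

$$
\int_D\varphi(\alpha(\xi))\,d\xi=v\int_{-1}^n\varphi(s)\,\psi(s)\,ds,\qquad\psi(s)=\tfrac12\big(1-\tfrac sn\big)^{n/2-1}. \tag{19}
$$

For all $n\ge2$ we have $\psi\ge\frac14$ on $[0,1]$, and $\psi(s)\le\frac12e^{1-s/2}$ on $(-1,n)$.

*Lower bound for $J_0$.* Let $q\ne0$. Consider the set of $\xi$ with $h/4\le\alpha(\xi)\le h/2$ and $\xi\cdot q\ge|q|/2$. There $n-|\xi+q|^2\le h/2-|q|\le-h/2$, so the integrand of $J_0$ is at least $h/4$.

On each sphere in this shell, with its uniform probability measure, the variable $U=(\xi\cdot q)^2/|q|^2$ satisfies
$$\mathbb EU=\frac{|\xi|^2}n\ge\frac34,\qquad \mathbb EU^2=\frac{3|\xi|^4}{n(n+2)}\le3(\mathbb EU)^2.$$
The Paley–Zygmund inequality gives $\mathbb P(U\ge\frac13\mathbb EU)\ge\frac4{27}$. By symmetry, $\xi\cdot q\ge|q|/2$ on a fraction at least $\frac2{27}$ of the sphere. By (19), the shell has volume at least $vh/16$. Hence $J_0\ge vh^2/864$.

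*Upper bound for $J_1$.* By (19),

$$
\int_D\chi(\alpha)\,d\xi\le\int_D\chi(\alpha)^{5/4}d\xi\le Cv,\qquad\int_{\mathbb R^n}(1+\alpha)^{15/2}d\xi\le Cv .
$$

Hölder's inequality with exponents $5/4$ and $5$ then gives

$$
\int_D\chi(\alpha(\xi))\,(1+\alpha(\xi+q'))^{3/2}d\xi\le Cv\qquad\text{for every }q'\in\mathbb R^n. \tag{20}
$$

Since $|\alpha(\xi)-\alpha(\eta)|\le\max(1+\alpha(\xi),1+\alpha(\eta))$, using (20) with $q'=0$ and $q'=q$ gives $J_1\le Cv$. This settles the case $|q|\ge1$.

Now let $|q|<1$. We have $|\alpha(\xi)-\alpha(\xi+q)|\le2|\xi\cdot q|+|q|^2$. On any centred sphere in $D$, the root mean square of the right side is at most $(2\sqrt{3/2}+1)|q|\le4|q|$. So the first part of $J_1$ is at most
$$8|q|^{3/2}\int_D\chi(\alpha)\,d\xi\le Cv|q|^{3/2}.$$

For the second part, $|\xi|\sin\theta$ is the distance from $\xi$ to the line spanned by $\xi+q$, so it is at most $|q|$. Hence $\sin^2\theta\le(\sin\theta)^{3/2}\le|q|^{3/2}|\xi|^{-3/2}$. The region $|\xi|\ge1$ contributes at most $Cv|q|^{3/2}$, by (20) with $q'=0$. On $|\xi|<1$ we have $\alpha>1$, so $\chi(\alpha)=1$. This region contributes at most

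$$
|q|^{3/2}(n+1)^{3/2}\frac{n\,\omega_n}{n-3/2}\le4(n+1)^{3/2}n^{-n/2}\,v\,|q|^{3/2}\le Cv|q|^{3/2}.
$$

This proves (18).

### Step 5. Conclusion

For small $q$, the error bound $h^{3/2}$ is larger than the gain $h^2$. Lemma 7 shows that their $\nu$-integrals are nevertheless comparable. By (17), (18) and Lemma 7,

$$
\sum_k(n-\lambda_k)_+^\gamma\le W_\gamma(n)-\frac{(n-1)\,v}{(2\pi)^n}\,(c_1-C_1\varepsilon)\,Q(1)
$$

with absolute constants $c_1,C_1>0$. Set $\gamma_0=1-\min\{\frac14,\frac{c_1}{2C_1}\}$. Then $c_1-C_1\varepsilon\ge c_1/2$ for $\gamma\in[\gamma_0,1]$.

By (19), $W_\gamma(n)\le C(n-1)(2\pi)^{-n}v|\Omega|$. By Lemma 6, $Q(1)\ge\frac13|\Omega|\min(1,n/R)$. Since $n/R=n^{3/2}/(R\sqrt\Lambda)$ when $\Lambda=n$, inequality (6) follows. ∎

## 5. Proofs of Proposition 3 and Theorem 4

**Proof of Proposition 3.** By scaling, take $\Omega=(0,2\pi)^n$. Then $(n-1)\omega_n\Lambda_k^{n/2}=k$. For $\kappa\ge1$ consider the divergence-free fields

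$$
u(x)=\sum_{l\in\mathbb Z^n,\ |l|\le\kappa}c_l\,e^{il\cdot x},\qquad c_l\in\mathbb C^n,\quad c_l\cdot l=0 .
$$

They satisfy $\|\nabla u\|^2\le\kappa^2\|u\|^2$ on $\Omega$. They form a space of dimension at least $(n-1)\omega_n\kappa^n-O(\kappa^{n-1})$.

Requiring $u=0$ on the $n$ hyperplanes $x_j=0$ imposes at most $n^2(2\kappa+1)^{n-1}$ linear conditions. By periodicity, such a field vanishes on all of $\partial\Omega$. It then lies in $V$, because $V=\{u\in H_0^1:\operatorname{div}u=0\}$ on bounded Lipschitz domains [T, Ch. I, Theorem 1.6].

By min–max, there is $A=A(n)\ge1$ such that

$$
\#\{k:\lambda_k\le\kappa^2\}\ge(n-1)\omega_n\kappa^{n-1}(\kappa-A).
$$

Taking $\kappa=\sqrt{\Lambda_k}+A$ gives $\lambda_k\le(\sqrt{\Lambda_k}+A)^2$. Now sum over $k\le m$ and use $\sum_{k\le m}\Lambda_k\le\frac n{n+2}m\Lambda_m+\Lambda_m$. ∎

**Proof of Theorem 4.** Take $V=H_0^1(\Omega)$, $X=X'=\mathbb R^n$ and $\Pi(\xi,\eta)=(2\pi)^{-n/2}\widehat{1_\Omega}(\xi-\eta)$. Identity (7) is unchanged. Inequality (10) holds with $n-1-\sin^2\theta$ replaced by $1$, and (3) and (4) follow as before.

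In Section 4 take $a=\alpha$. Then (17) holds with $n-1$ replaced by $1$ and without the $\sin^2\theta$ term in $J_1$. Steps 4 and 5 apply unchanged. ∎
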